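\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\fE}{\mathfrak E}\newcommand{\fN}{\mathfrak N}
\newcommand{\sA}{\mathsf A}\newcommand{\sL}{\mathsf L}
\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\fl}[1]{\lfloor #1\rfloor}\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\pos}{pos}\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\wt}{wt}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
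\newtheorem*{conjecture}{Conjecture}

\title[Reductions of crystabelline representations over unramified fields]{On the reductions of two-dimensional crystabelline representations over unramified fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an unramified extension of $\QQ_p$, with $p\ge13$. A two-dimensional crystabelline representation of $G_K$ of given weights and wildly ramified type depends on a Frobenius eigenvalue and on $[K:\QQ_p]-1$ Hodge parameters. For all regular weights, all such types and all non-critical parameters, we decide whether the reduction modulo $p$ is generic, and when it is we compute it by a closed formula. On inertia it depends only on the valuations of the parameters. We deduce versions over $K$ of the Buzzard--Gee conjecture on the integrality of slopes. The proof does not use a $p$-adic Langlands correspondence. It builds Kisin modules out of Pad\'e approximants to the wild character.
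\end{abstract}
\maketitle

\section{Introduction}

Let $p\ge13$ be a prime, let $K$ be the unramified extension of $\QQ_p$ of degree $f$, and let $q=p^f$. We fix a totally ramified cyclic extension $L/K$ of degree $p^n$ with $n\ge1$, a uniformizer $\pi$ of $L$, the abelian extension $L'=L(\pi^{1/(q-1)})$ of $K$, and a character $\varepsilon$ of $\Gal(L'/K)$ whose order is divisible by $p^n$. The conductor of $\varepsilon$ is then $p^{n+1}$. We normalize the valuation $v$ on $\overline\QQ_p$ by $v(p)=(p-1)p^{n-1}$, so that $\QQ_p(\varepsilon)$ has value group $\ZZ$.

Our subject is the family of two-dimensional crystabelline representations $V_{h,a,\varepsilon}$ of $G_K$ defined in section~\ref{secCrys}. Here $h=(h_i)$ and $a=(a_i)$ are indexed by $i\in\ZZ/f$, the labelled Hodge--Tate weights are $(0,h_i)$ with $h_i\ge1$, and $a_i\in\overline\QQ_p^\times$. The product of the $a_i$ is a Frobenius eigenvalue, and the other $f-1$ degrees of freedom locate the Hodge filtration. We call the $v(a_i)$ the \emph{partial slopes} and their sum the \emph{slope}. The problem is to compute the semisimplified reduction $\overline V_{h,a,\varepsilon}$. One motivation is conjecture~4.2.1 in \cite{BG}.

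\begin{conjecture}[Buzzard--Gee]
If $f=1$ and the slope is not an integer, then $\overline V_{h,a,\varepsilon}$ is irreducible.
\end{conjecture}

Arsovski \cite{Ars} studied this for slopes below $\frac{p-1}2$. He showed that it holds there apart from explicit exceptions at half-integers, and he gave a short list of possible reductions. His method is the $p$-adic Langlands correspondence, which is available only for $f=1$. For $f>1$, Buzzard and Gee doubted that the crystalline form of their conjecture has any analogue, because of the Hodge parameters (see the end of subsection~4.1 in \cite{BG}). We show that in the crystabelline case the dependence on these parameters follows a piecewise linear law.

\subsection{The main theorem}
For $i\in\ZZ/2f$, let $\tilde\omega_i$ be the fundamental characters of level $2f$ of $I_K$ formed with $\pi^{1/(q^2-1)}$. They are numbered as in section~\ref{secCrys}, so that $\tilde\omega_{i-1}=\tilde\omega_i^p$. Let $\omega_i=\tilde\omega_i\tilde\omega_{i+f}$. We call a two-dimensional representation of $G_K$ over $\overline\FF_p$ \emph{generic} if the ratio of its two inertial characters is $\prod_i\tilde\omega_i^{n_i}$ with $6\le n_i\le p-7$ for all $i$.

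Let $N$ be a positive multiple of $p^n$. For $0<j<N$, let
\[
\ell(j)=\begin{cases}p^{\ord_pj}&\text{if }p^n\nmid j,\\ v\bigl(j(N-j)p^{1-n}\bigr)&\text{if }p^n\mid j.\end{cases}
\]
For $\kappa\in\ZZ_{(p)}$ with residue $r\in\{0,\dots,p-1\}$, let
\begin{align*}
\sL(\kappa,m)&=m-\Bigl\lfloor\frac{m+r}p\Bigr\rfloor,\\
\sA(\kappa,m)&=\frac12\sum_{0<j\le m}\ell(j)-\frac12\sum_{m<j<N}\ell(j)+\frac{p+1}{2p}N\\
&\qquad-m-r-\Bigl\lfloor\frac{m+r}p\Bigr\rfloor-\frac{p-1}p(\kappa-r).
\end{align*}
The second formula is for $0\le m<N$, and we put $\sA(\kappa,-1)=-\infty$ and $\sA(\kappa,N)=\infty$. For $0\le c\le2N$, let $S_N(\kappa,c)$ be the open segment of points $(\alpha,\lambda)\in\mathbb R^2$ with
\[
\sA(\kappa+1,\ce{c/2}-1)<\alpha<\sA(\kappa,\fl{c/2})
\]
and
\[
\lambda=\begin{cases}\sL(\kappa,m)&\text{if }c=2m,\\ \sL(\kappa+1,m)+\alpha-\sA(\kappa+1,m)&\text{if }c=2m+1.\end{cases}
\]

Let $N_i=h_ip^n$. A \emph{cell} is a family of integers $(c_i,r_i)_{i\in\ZZ/f}$ such that
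\[
0\le c_i\le2N_i,\qquad 6\le r_i\le p-7,\qquad \overline\varepsilon|_{I_K}=\textstyle\prod_i\omega_i^{c_i+r_i-N_i}.
\]
It determines $\sigma_i,\kappa_i\in\frac1{q-1}\ZZ$ and segments $S_i$ by
\[
\kappa_i=p\sigma_{i-1}+r_i=\sigma_i+N_i-c_i,\qquad S_i=S_{N_i}(\kappa_i,c_i).
\]
There are two sequences of signs $s=(s_i)_{i\in\ZZ/2f}$ with $s_i=(-1)^{c_i}s_{i-1}$. For each, let $d_i(s)=\fl{c_i/2}$ if $s_{i-1}=1$, and $d_i(s)=\ce{c_i/2}+r_i$ if $s_{i-1}=-1$.

\begin{theorem}\label{main}
The reduction $\overline V_{h,a,\varepsilon}$ is generic if and only if there are a cell and points $(\alpha_i,\lambda_i)\in S_i$ such that
\begin{equation}\label{eqMain}
v(a_i)=\lambda_i+\tfrac12(\alpha_{i+1}-\alpha_i)\qquad\text{for all }i\in\ZZ/f.
\end{equation}
For any such cell,
\[
\overline V_{h,a,\varepsilon}|_{I_K}\cong\bigoplus_s\prod_{i\in\ZZ/2f}\tilde\omega_i^{d_i(s)}.
\]
If $\sum c_i$ is odd then the reduction is irreducible. If $\sum c_i$ is even then it is a sum of two characters. The one indexed by $s$ sends an arithmetic Frobenius of $L'$ to the reduction of $C_s\prod_{i\in\ZZ/f}a_i^{s_i}$, where $C_s$ depends on the cell but not on $a$.
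\end{theorem}

The constants $C_s$ are described in section~\ref{secA}. For $f=2$, the solutions of \eqref{eqMain} for a given cell have one of three shapes. If $c_0,c_1$ are even, they form a segment on which the slope is a fixed integer. If exactly one is odd, they form a two-dimensional region of irreducible reductions. If both are odd, they form a segment of reducible reductions on which $v(a_0/a_1)$ is fixed and the slope varies. So the conjecture does not extend literally to $f>1$. The next two corollaries replace it.

\begin{corollary}\label{corSigns}
If $\overline V_{h,a,\varepsilon}$ is generic and reducible, then $\sum_i\pm v(a_i)\in\frac{p-1}{q-1}\ZZ$ for some choice of signs. If also $\overline\varepsilon^{\,p-1}=1$, then this sum is an integer.
\end{corollary}

\begin{corollary}\label{corInt}
Let $\psi_1\oplus\psi_2$ be generic. There are $f$ proper subspaces of $\mathrm{Ext}^1_{G_K}(\psi_2,\psi_1)$, independent of $h$ and $a$, with the following property. If a lattice in $V_{h,a,\varepsilon}$ reduces to an extension outside these subspaces, then the slope is an integer.
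\end{corollary}

There is no bound on $f$, the weights, the conductor or the slope. When the reduction is not generic, theorem~\ref{main} detects this but does not identify it. We do not treat ramified $K$ or tame types.

\subsection{Relation to modular forms and to earlier work}
Consider a Hilbert newform of regular weight and a prime $\mathfrak p$ with completion $K$, at which the level and the conductor of the nebentypus are both $\mathfrak p^{n+1}$. Its local Galois representation is a twist of some $V_{h,a,\varepsilon}$, or is critical in the sense of section~\ref{secCrys}. Corollary~\ref{corInt} extends to the critical case: by section~3.3 of \cite{Kis08}, a critical representation is a limit of non-critical lifts of the same type of the same residual representation. So the corollary is an integrality theorem for the slopes of the normalized operator $U_{\mathfrak p}$. Slopes of Hilbert forms near the boundary of weight space were computed by Birkbeck \cite{Bir}, and were studied for totally split $p$ by Ren and Zhao \cite{RZ}.

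The case $f=2$ also applies to $G_{\QQ_p}$. Take a potentially crystalline representation of regular weight whose Weil--Deligne representation is induced from a character $\theta$ of $\QQ_{p^2}^\times$, with $\theta/\theta^c$ wildly ramified. Either it is itself induced, or its restriction to $G_{\QQ_{p^2}}$ is a twist of some $V_{h,a,\varepsilon}$. So theorem~\ref{main} gives, on inertia, the generic reductions of these supercuspidal representations in every weight.

For $f=1$, the slopes belonging to generic reducible residual representations are known by work of Liu, Truong, Xiao and Zhao \cite{LTXZ}; see also \cite{BP26,Wan}. For $f>1$, the explicit computations that we know of concern small weights, as in \cite{CDM,GLS}, or representations close to split or induced ones, as in \cite{Dou}. Bhatt, Gee and Kisin \cite{BGK} constrain crystalline reductions in terms of the weights. We know of no earlier formula for $f>1$ that covers all weights and slopes.

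Several ideas in the proof are borrowed. Orthogonal polynomials solve triangular factorization problems, as in \cite{FIK}. Successive factorization makes a Frobenius matrix integral, as in \cite{BL,CDM}. Our use of periodic points follows Lubin \cite{Lub}. Lemma~\ref{lemGhost} finds a valuation by locating zeros at classical weights, in the spirit of the ghost series of Bergdall and Pollack \cite{BP}. The case $h=1$, $m=0$ of proposition~\ref{propTable} concerns Lagrange resolvents, whose minimal valuation was found by Burungale, Kobayashi and Ota \cite{BKO}.

\section{Crystabelline representations}\label{secCrys}

Number the embeddings $\tau_i:K\to\overline\QQ_p$ so that $\tau_{i-1}=\tau_i\circ\varphi$, and extend each of them to $L'$. The character $\tilde\omega_i$ is the reduction of $g\mapsto g(\pi^{1/(q^2-1)})/\pi^{1/(q^2-1)}$, followed by an embedding of $\FF_{q^2}$ that extends $\overline\tau_i$.

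Let $D=\bigoplus_iD_i$, where $K$ acts on $D_i=\overline\QQ_pe_i\oplus\overline\QQ_pe_i'$ through $\tau_i$. Frobenius and $g\in\Gal(L'/K)$ act by
\[
\varphi(e_i)=a_ie_{i+1},\quad\varphi(e_i')=p^{h_i}a_i^{-1}e_{i+1}',\quad g(e_i)=e_i,\quad g(e_i')=\varepsilon(g)^{-1}e_i'.
\]
Give $L'\otimes_KD$ the Galois-stable filtration whose $\tau_i$-component has jumps $0,h_i$ and Hodge line spanned by $e_i+e_i'$. We assume $0\le\sum v(a_i)\le\sum v(p^{h_i})$, which is weak admissibility. Then $V=V_{h,a,\varepsilon}$ is defined by $D_{\rm cris}(V^*|_{G_{L'}})=D$.

Consider any potentially crystalline representation of regular weight whose Weil--Deligne representation is a sum of two characters with wildly ramified ratio. We call it \emph{critical} if one of its Hodge lines is an eigenline for inertia. If it is not critical, then rescaling the eigenvectors shows that it is a twist of some $V_{h,a,\varepsilon}$, for a suitable $L$.

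\section{Notation}

Let $E/\QQ_p$ be a finite coefficient field, which we enlarge freely, with integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. The following symbols are used throughout.

\begin{center}
\begin{tabular}{r|l}
$\rho$ & $1-1/p=v(\pi)$.\\
$g$ & an element of wild inertia which generates $\Gal(L/K)$.\\
$\zeta$ & $\varepsilon(g)^{-1}$, a primitive $p^n$th root of unity; $v(\zeta-1)=1$.\\
$\cS$ & the principal ideal domain $\OO[[u]][1/u]$.\\
$x\approx y$ & $x=yz$ for some $z$ with $v(z-1)>0$.\\
$\|\theta\|$ & the distance from $\theta$ to $\ZZ$.\\
$\kappa$ is good & $\kappa\in\ZZ_{(p)}$ and $\kappa\not\equiv0,\pm1\bmod p$.
\end{tabular}
\end{center}

The exponents of a Laurent series may lie in any one coset of $\ZZ$ in $\mathbb R$. Let $v_t(\sum b_ju^j)=\min(v(b_j)+jt)$. This is concave in $t$. We extend $v_t$ to quotients, and to matrices by taking the minimum over the entries. ``On $I$'' means on the annulus $v(u)\in I$.

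For $0<\theta<1$ and $t>0$, let $\cA_\theta$ be the algebra of matrices $\left(\begin{smallmatrix}F_{11}&u^{-\theta}F_{12}\\u^\theta F_{21}&F_{22}\end{smallmatrix}\right)$, where the $F_{ab}$ have integer exponents and converge on $\{t\}$. It is the orthogonal sum of the subalgebras $\cA_\theta^+$ and $\cA_\theta^-$ in which all exponents are positive and non-positive, respectively.

\begin{lemma}\label{lemFact}
If $\Xi\in\cA_\theta$ and $v_t(\Xi-1)>0$, then $\Xi=\Xi^+\Xi^-$ for unique $\Xi^\pm\in1+\cA^\pm_\theta$ with $v_t(\Xi^\pm-1)>0$. The maps $\Xi\mapsto\Xi^\pm$ do not increase distances. The same holds with the factors in the opposite order.
\end{lemma}
\begin{proof}
Write $\Xi^\pm=1+X^\pm$ and $X=X^++X^-$. Apply the contraction principle to the equation $X=\Xi-1-X^+X^-$.
\end{proof}

Note that $\Xi^+$ is invertible on $[t,\infty)$, and that $\Xi^-$ is invertible on $[0,t]$ and congruent to $1$ modulo $\varpi$.

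\section{A wildly ramified power series}

Choose $\gamma=\gamma_1u+\gamma_2u^2+\cdots\in\OO_K[[u]]$ with $\gamma(\pi)=g(\pi)$. Powers of $\gamma$ denote iterates.

\begin{lemma}\label{lemDyn}
We have $\gamma_1\equiv1\bmod p$, and $\gamma_2$ and $\gamma_2^2-\gamma_3$ are units. The fixed points of $\gamma$ in the open unit disc lie in $p\OO_K$. Its other periodic points form one cycle of length $p^j$ for each $j\ge1$. This cycle is the set of roots of an Eisenstein polynomial $F_j$, and its multiplier $M_j$ lies in $1+p^{j+1}\OO_K^\times$. The reduction $\overline\gamma$ has no non-zero periodic points.
\end{lemma}
\begin{proof}
Let $i_j=\ord(\overline\gamma^{\,p^j}(u)/u-1)$. Since $K$ is unramified, the lower breaks of $L/K$ are $1,1+p,\dots$. So $i_0=1$, and $i_1=1+p$ if $n\ge2$. The series
\[
(\gamma^{p^j}(u)-u)/(\gamma^{p^{j-1}}(u)-u)\in\OO_K[[u]]
\]
has constant term in $p\OO_K^\times$. For $j=n$ it vanishes at $\pi$, so it is a unit times the minimal polynomial of $\pi$. This gives $i_1=1+p$ when $n=1$ as well.

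For odd $p$ and $i_0=1$, the following are equivalent by sections~3 and~4 of \cite{LRL}: $i_1=1+p$; $\gamma_2^2\not\equiv\gamma_3$; and $i_j=1+\dots+p^j$ for all $j$. Hence the displayed series is a unit times an Eisenstein polynomial $F_j$ of degree $p^j$. All periods are powers of $p$, by lemma~2.1 of \cite{LRL}, so only the multiplier remains.

Let $x$ be a root of $F_j$. The element $M_j-1\in\OO_K$ is a unit times $F_j'(x)(\gamma^{p^{j-1}}(x)-x)$. In units of $v(x)$, its valuation is
\[
\sum_{l<j}(p^{j-l}-p^{j-l-1})(i_l+1)+i_{j-1}+1=(j+1)p^j.\qedhere
\]
\end{proof}

We let $\gamma$ act on functions by substitution, with $\gamma(u^j)=u^j(\gamma(u)/u)^j$ for $j\in\ZZ_{(p)}$. In lemmas~\ref{lemGap}--\ref{lemToda} we work over any complete valued field over $\OO_K$, with an element $T$ such that $v(T)=1$ and $2<v(p)\le\infty$.

\begin{lemma}\label{lemGap}
Let $R\ne0$ be $u^j$ times a meromorphic function on a neighbourhood of $t$, with $j\in\ZZ_{(p)}$. Then $v_t(\gamma(R)/R-1-T)$ equals $1$ if $t>1$, and is at most $1+t$ if $1/p<t<\rho$.
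\end{lemma}
\begin{proof}
The operator $\gamma-1$ raises $v_t$ by at least $\min(t,v(p))$, which gives the first claim.

For the second, by continuity in $t$ we may assume that $R$ is a Laurent series. Write $R=R'+R''$, where $R''$ collects the exponents divisible by $p$. For $j$ prime to $p$, let $j^+$ be the next exponent prime to $p$. Modulo $p$, the coefficient of $u^{j^+}$ in $\gamma(u^j)$ is
\begin{equation}\label{eqPivot}
j\gamma_2\ \text{ if }j^+=j+1,\qquad\gamma_2^2-\gamma_3\ \text{ if }j^+=j+2.
\end{equation}
So $R'\mapsto((\gamma-1)R')'$ is congruent modulo $p$ to an integral operator $\Gamma$ which sends $u^j$ to a unit times $u^{j^+}$ plus higher terms. The operator $\Gamma^{-l-1}$ is integral and lowers exponents by at most $2+l/\rho$. As $t<\rho$, the series $(\Gamma-T)^{-1}=\sum_{l\ge0}T^l\Gamma^{-l-1}$ converges and lowers $v_t$ by at most $2t$.

Let $S=(\gamma-1-T)R$ and $\mu=\min(v_t(S),v(p)+v_t(R))$. Modulo $p$, the operator $\gamma-1$ preserves the exponents divisible by $p$, and it raises $v_t(R'')$ by more than $1$. The two components of $S$ therefore give
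\[
v_t(R')\ge\mu-2t,\qquad 1+v_t(R'')\ge\min(v_t(S),t+v_t(R'))\ge\mu-t.
\]
So $\mu\le v_t(R)+1+t$. Since $v(p)>1+t$, this forces $\mu=v_t(S)$.
\end{proof}

\section{Hankel determinants}\label{secHankel}

The goal of this section is proposition~\ref{propTable}, which produces the functions $\sL$ and $\sA$.

\subsection{Eigenseries}
Fix a coset $J$ of $\ZZ$ in $\ZZ_{(p)}$ and a series $w\in1+p\OO_K[[u]]$. A two-sided series $B=\sum_{j\in J}b_ju^j$ is \emph{tempered} if $v(b_j)+\rho j$ is bounded below. Tempered series can be multiplied by bounded power series, and $\gamma$ acts on them. Their lower tails converge on $[0,\rho)$. An \emph{eigenseries} is a non-zero tempered $B$ with $w\gamma(B)=(1+T)B$. The rank $\rk B\le\infty$ is the least degree of a non-zero polynomial that kills $B$.

Let $\Lambda=\OO_K[[T,p/T]]$. Choose $\wt:J\to\ZZ$ so that $\wt(j)-\wt(j+1)$ is $1$ if $p\nmid j$ and $0$ if $p\mid j$.

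\begin{lemma}\label{lemFamily}
There is a solution of $w\gamma(B)=(1+T)B$ with $b_j\in T^{\wt(j)}\Lambda^\times$ for all $j$. Every eigenseries is a scalar multiple of its specialization.
\end{lemma}
\begin{proof}
Put $b_j=T^{\wt(j)}x_j$, and divide the equation for the coefficient of $u^j$ by $T^{\wt(j)+1}$. If $p\mid l$ then $w\gamma(u^l)\equiv u^l$ modulo $(p,u^{l+p})$. So the new equation has coefficients in $\Lambda$. Modulo the maximal ideal it says that $x_j$ is a multiple of $x_l$, where $l$ is the largest exponent below $j$ that is prime to $p$. The multiplier is one of the units in \eqref{eqPivot}.

Fix $j_0$ prime to $p$. The map $\Lambda^J\to\Lambda^J\times\Lambda$ given by the equations and by $x_{j_0}$ is bijective modulo the maximal ideal, hence bijective. Take the solution with $x_{j_0}=1$. After specialization, the same argument shows that a bounded solution $(x_j)$ with $x_{j_0}=0$ is zero. Boundedness is temperedness, because $\wt(j)+\rho j$ is bounded.
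\end{proof}

Let $H_m^\kappa=\det(b_{\kappa+j+l})_{0\le j,l<m}$, with $H_0^\kappa=1$.

\begin{lemma}\label{lemPade}
Let $B$ be an eigenseries, let $\kappa\in J$ be good, and let $0\le m<\rk B$. There is a unique monic $P=P_m^\kappa$ of degree $m$ such that
\[
PB=B^-+B^+,\qquad B^-=Au^{\kappa+m}+\text{lower terms},\quad B^+=A^+u^{\kappa+2m+1}+\text{higher terms}.
\]
The number $A=A_m^\kappa$ is non-zero. The series $u^{-m}P$ and $u^{-\kappa-m}B^-/A$ are integral, reduce to $1$, and have $v_t\ge-1$ for $1/p<t<\rho$. Moreover
\begin{equation}\label{eqCas}
TA^+P(0)\approx\kappa\gamma_2A.
\end{equation}
\end{lemma}
\begin{proof}
Let $P\ne0$ be any polynomial of degree at most $m$ for which $PB$ has this shape. It exists because there are $m$ linear conditions. Put
\[
W=w\gamma(B^-)P-(1+T)B^-\gamma(P)=(1+T)B^+\gamma(P)-w\gamma(B^+)P.
\]
By the second expression, all exponents of $W$ are at least $\kappa+2m+1$. If $B^+\ne0$, its lowest term is $T+O(p)$ times the product of the lowest terms of $B^+$ and $P$. So $B^-=0$ would force $PB=0$, which is excluded.

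Rescale $P$ and $B^-$ separately so that both have $v_0=0$. Then $W$ is integral. Let the orders of their reductions be $m-l$ and $\kappa+m-l'$, with $l,l'\ge0$. For $R=B^-/P$ we have
\[
w\gamma(R)/R-1-T=W/(B^-\gamma(P)).
\]
So for $1/p<t<\rho$, lemma~\ref{lemGap} gives
\[
(l+l')t\le-v_t(u^{-m}P)-v_t(u^{-\kappa-m}B^-)\le1.
\]
Hence $l+l'\le1$, and the order $\kappa+l-l'$ of $\overline R$ is prime to $p$. Then $\gamma(\overline R)/\overline R-1$ has order exactly $1$. It has order at least $1+l+l'$, so $l=l'=0$.

Thus every such $P$ has degree $m$, which gives uniqueness. The bounds on $v_t$ follow from the display, in which both valuations are non-positive. Comparing the coefficients of $u^{\kappa+2m+1}$ in the two expressions for $W$ gives \eqref{eqCas}.
\end{proof}

By Cramer's rule,
\[
A=\frac{H_{m+1}^\kappa}{H_m^{\kappa+2}},\qquad A^+=(-1)^m\frac{H_{m+1}^{\kappa+1}}{H_m^{\kappa+2}},\qquad P(0)=(-1)^m\frac{H_m^{\kappa+1}}{H_m^{\kappa+2}},
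\]
and all of these determinants are non-zero. If $m=\rk B$ is finite then $H_m^j\ne0$ for every $j$, and we let $P_m^\kappa$ be the minimal polynomial of $B$. So for good $\kappa$ and $m\le\rk B$ we can define
\[
\xi_m^\kappa=\kappa\,\frac{H_m^\kappa H_m^{\kappa+2}}{(H_m^{\kappa+1})^2},\qquad\eta_m^\kappa=\kappa\,\frac{H_{m+1}^\kappa H_{m-1}^{\kappa+2}}{(H_m^{\kappa+1})^2},\qquad\eta_0^\kappa=0.
\]

\begin{lemma}\label{lemToda}
These numbers are integral, and they reduce to $\kappa+m$ and $m$, respectively. Whenever the terms are defined,
\begin{equation}\label{eqSteps}
\frac{P_m^\kappa(0)}{P_{m-1}^\kappa(0)}\approx-\frac T{\gamma_2\xi_m^\kappa},\qquad\frac{A_m^\kappa}{A_{m-1}^\kappa}=\frac{\eta_m^\kappa}{\xi_m^\kappa}.
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{eqCas} says that
\[
\Theta_m^\kappa:=\kappa\,\frac{H_{m+1}^\kappa H_m^{\kappa+2}}{H_{m+1}^{\kappa+1}H_m^{\kappa+1}}\approx\frac T{\gamma_2}.
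\]
The first ratio in \eqref{eqSteps} equals $-\Theta_{m-1}^\kappa/\xi_m^\kappa$, and the second formula is immediate.

Every good number has a good neighbour, so suppose that $\kappa$ and $\kappa+1$ are good. The relations $\Theta_m^{\kappa+1}\approx\Theta_m^\kappa\approx\Theta_{m-1}^{\kappa+1}$ give
\[
\xi_{m+1}^\kappa\approx\xi_m^{\kappa+1},\qquad\eta_m^{\kappa+1}\approx\eta_m^\kappa.
\]
(If $m=\rk B$ then both $\eta$'s vanish.) The Desnanot--Jacobi identity gives $\xi_m^\kappa-\eta_m^\kappa=\kappa$. The first claim now follows for $\kappa$ and $\kappa+1$ together, by induction on $m$.
\end{proof}

\subsection{The eigenseries of a wild character}
Let $h\ge1$, $Z=F_n^h$ and $N=hp^n$. Let $\chi$ be the function which equals $\zeta^l$ near $\gamma^l(\pi)$, so that $\gamma(\chi)=\zeta\chi$. Near this cycle we use the branch $u^j=\pi^j(u/\pi)^j$. Put
\begin{equation}\label{eqMoments}
b_j=\sum_{Z(x)=0}\mathrm{Res}_x\,\chi u^{N-1-j}\frac{du}Z,\qquad w=\frac{\gamma(u^{-N}Z)}{u^{-N}Z}.
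\end{equation}
For a polynomial $P$ and $\sigma\in J$, let $Q$ be the polynomial of degree less than $N$ with
\begin{equation}\label{eqInterp}
Q\equiv\chi u^{-\sigma}P\bmod Z.
\end{equation}
By partial fractions, the terms of $PB$ with exponent less than $\sigma+N$ add up to $u^{\sigma+N}Q/Z$. For $P=1$ the function $(\gamma-\zeta)(u^\sigma Q)$ is divisible by $Z$. It follows that $B$ is an eigenseries for $T=\zeta-1$. Its minimal polynomial is $Z$.

Below we use only that $\pi$ is a root of $F_n$. So, keeping $\gamma$ fixed, we may also replace $n$ by $1$ and renormalize $v$.

\begin{lemma}\label{lemGhost}
For good $\kappa$ and $0<m<N$ we have $v(\eta_m^\kappa)=\ell(m)-1+\ex(\kappa,m)$, where $\ex(\kappa,m)$ does not depend on $n$, $h$ or $\zeta$.
\end{lemma}
\begin{proof}
Keep $w$, and consider the family $B$ of lemma~\ref{lemFamily} on the annulus $0<v(T)<v(p)/2$. We compute the divisor of $\eta_m^\kappa$ as a function of $T$. At each point we normalize $v$ by $v(T)=1$.

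\emph{Step 1: the points of finite rank.} Multiplication by $u-x$ is injective on tempered series unless $v(x)=\rho$. So passing to a lower tail identifies tempered series of finite rank with finite sums of principal parts on the circle $v(u)=\rho$. This is compatible with $\gamma$. A finite-dimensional space of such series which is stable under $w\gamma$ is therefore supported on the roots of some $F_j$, and then $v(T)$ is the valuation of a primitive $p^j$th root of unity minus one.

Let $k_j$ be the multiplicity of $F_j$ in $Z$. On poles of order $l$ modulo poles of lower order, the eigenvalues of $w\gamma$ are the roots of $X^{p^j}=M_j^{k_j-l}$. These are distinct as $l$ varies, so $w\gamma$ is semisimple. We conclude that $B$ has finite rank exactly at the points
\[
1+T=\zeta'M_j^{(k_j-l)/p^j}\qquad(j,l\ge1,\ \zeta'\text{ of order }p^j),
\]
where $M_j^{1/p^j}\in1+p\OO_K^\times$. At such a point the minimal polynomial is $Z'=F_j^l$, of degree $N'=lp^j$.

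\emph{Step 2: orders of vanishing.} Let $\kappa'\in\{\kappa,\kappa+1,\kappa+2\}$. We have seen that $H_m^{\kappa'}\ne0$ wherever $m\le\rk B$. Consider a point of rank $N'<m$, and let $\dot B$ be the derivative in $T$ there. It is tempered and $(w\gamma-1-T)\dot B=B$. By semisimplicity it has infinite rank. So $\tilde B=(u^{-N'}Z')^2\dot B$ is an eigenseries of infinite rank, for a different $w$.

The number $H_m^{\kappa'}$ is the determinant of the form
\[
(G,G')\mapsto\text{the coefficient of $u^{\kappa'+2m-2}$ in }GG'B
\]
on polynomials of degree less than $m$. Use the basis $1,\dots,u^{N'-1},Z',\dots,u^{m-N'-1}Z'$. At our point the first diagonal block is invertible and the other three blocks vanish. The derivative of the second diagonal block has determinant $H_{m-N'}^{\kappa'}(\tilde B)\ne0$. So $H_m^{\kappa'}$ vanishes to order exactly $m-N'$.

Hence $\eta_m^\kappa$ has no poles, and its zeros are simple and are the points of rank $m$. If $p^b$ exactly divides $m$, there is one such zero $x$ for each $\zeta'\ne1$ with $\zeta'^{p^b}=1$.

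\emph{Step 3: the valuation.} The specialization of $B$ to $\FF_q((T))$ is independent of $w$. It has infinite rank by lemma~\ref{lemDyn}, so the $H_m^{\kappa'}$ have non-zero images in $\FF_q((T))$. Thus $v(\eta_m^\kappa)=\ord_T(\overline\eta_m^\kappa)\,v(T)$ when $v(T)/v(p)$ is small. The function $\eta_m^\kappa/\prod_x(T-x)$ has no zeros or poles, so on the whole annulus
\[
v(\eta_m^\kappa)=\sum_xv(T-x)+\ex(\kappa,m)\,v(T),\qquad\ex(\kappa,m)=\ord_T(\overline\eta_m^\kappa)-p^b+1.
\]
Take $T=\zeta-1$. A zero with $\zeta'\ne\zeta$ contributes $v(\zeta-\zeta')$. If $b<n$, these contributions add up to $p^b-1$. If $b\ge n$, they add up to $v(m)-1$, and the zero with $\zeta'=\zeta$ contributes $v(p(h-m/p^n))$. In both cases the total is $\ell(m)-1$.
\end{proof}

\begin{proposition}\label{propTable}
Let $\kappa$ be good, $0\le m<N$, and $\sigma=\kappa+2m+1-N$. There is a unique solution $(P,Q)$ of \eqref{eqInterp} with $P$ monic of degree $m$ and $Q=Au^{N-1-m}+\text{lower terms}$. We have
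\[
v(P(0))=\sL(\kappa,m),\qquad v(A)=\sA(\kappa,m).
\]
The series $u^{-m}P$ and $u^{m+1-N}Q/A$ are integral, reduce to $1$, and have $v_t\ge-1$ for $1/p<t<\rho$.
\end{proposition}
\begin{proof}
Everything but the two valuations is lemma~\ref{lemPade}.

An automorphism over $K(\zeta)$ multiplies all the $b_j$ by one root of unity, so $\xi_m^\kappa\in K(\zeta)$. Hence $v(\xi_m^\kappa)\ge1$ if $p\mid\kappa+m$, and $v(\xi_m^\kappa)=0$ otherwise. Since $P_N^\kappa=Z$ and $v(Z(0))=N-N/p$, equation \eqref{eqSteps} gives $\sum_{m=1}^Nv(\xi_m^\kappa)=N/p$. So each of the $N/p$ non-zero terms is $1$. This proves the formula for $P(0)$.

If $(P,Q)$ belongs to $(\chi,\kappa,m)$, then $(Q/A,P/A)$ belongs to $(\chi^{-1},-\kappa,N-1-m)$. Therefore
\begin{equation}\label{eqDual}
A_m^\kappa(\chi)\,A_{N-1-m}^{-\kappa}(\chi^{-1})=1.
\end{equation}
If $p\nmid m$ then $\ex(\kappa,m)=0$, by lemma~\ref{lemToda}. If $p\mid m$, then \eqref{eqSteps}, \eqref{eqDual} and $\ell(m)=\ell(N-m)$ give $\ex(\kappa,m)=\ex(-\kappa,N-m)$. With $n=1$, the number $N$ can be any multiple of $p$. So $\ex(\pm\kappa,m)$ takes a single value $X$ on all positive multiples $m$ of $p$.

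Let $r$ be the residue of $\kappa$. By lemma~\ref{lemFamily}, $A_0^\kappa=b_\kappa$ has valuation $C-\rho(\kappa-r)-r$ for a constant $C$. This constant does not depend on $J$, because $\pi^\kappa b_\kappa$ is continuous in $\kappa\in\ZZ_p$ and each $J$ is dense. By Galois conjugation it is the same for $\chi$ and $\chi^{-1}$. So \eqref{eqSteps} and lemma~\ref{lemGhost} give
\[
v(A_m^\kappa)=\sA(\kappa,m)+X\fl{m/p}+C'
\]
with a constant $C'$. One checks that $\sA(\kappa,m)+\sA(-\kappa,N-1-m)=0$. Hence \eqref{eqDual} gives $2C'=-X(N/p-1)$, and it remains to show that $X=0$.

Take $n=1$, and let $b_j^{(h)}$ denote \eqref{eqMoments} for $h=1,2$. The formula just obtained gives
\[
v(b_\kappa^{(1)})-v(b_\kappa^{(2)})=p-2+X/2.
\]
On the other hand, the form $\chi\,d(u^{p-\kappa}/F_1)$ has no residues. If $F_1'=\sum_{l<p}\phi_lu^l$, this says that
\[
(p-\kappa)b_\kappa^{(1)}=\sum_{l<p}\phi_l\,b^{(2)}_{\kappa+p-1-l}.
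\]
All $\phi_l$ are divisible by $p$. Since $v(F_1'(\pi))=(2p-2)v(\pi)$, we have $v(\phi_{p-2})=v(p)=p-1$, and $p^2\mid\phi_l$ for $l<p-2$. By lemma~\ref{lemFamily}, the term with $l=p-2$ has valuation $v(b_\kappa^{(2)})+p-2$, and all other terms have larger valuation. So $X=0$.
\end{proof}

\section{Kisin modules and their local models}

\subsection{The Kisin module}\label{subKisin}
In the $i$th component we apply $\tau_i$ to $\gamma$ and $F_n$, and we put $Z_i=F_n^{h_i}$. The group $\Gal(L'/L)$ acts on $u^{1/(q-1)}$ as it does on $\pi^{1/(q-1)}$. Let $J_i$ be the set of $\sigma\in\frac1{q-1}\ZZ$ for which $u^{-\sigma}e_i'$ is invariant. The condition on $\overline\varepsilon$ in the definition of a cell says exactly that $\sigma_i\in J_i$.

Let $\cE_i$ be the vector bundle on the punctured open unit disc with sections
\begin{equation}\label{eqSections}
(Qe_i+Pu^{-\sigma}e_i')/Z_i,\qquad Q\equiv\chi u^{-\sigma}P\bmod Z_i,
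\end{equation}
where $\sigma\in J_i$ and $P,Q$ are analytic. This allows poles of order $h_i$ along the Hodge line, which at $g^l(\pi)$ is spanned by $\zeta^le_i+e_i'$.

Let $L_\infty=L(\pi^{1/p^\infty})$ and $\varphi(u)=u^p$. Fix a $G_K$-stable lattice in $V^*$. Take its Kisin module over $L'$, invert $u$, and take invariants under $\Gal(L'/L)$. We obtain free $\cS$-modules $\fN_i$ of rank two with the following properties.

\begin{enumerate}
\item[(K1)] The elements of $\fN_i$ are combinations of $e_i$ and $u^{-\sigma}e_i'$ with coefficients meromorphic on the open unit disc. They generate a bundle $\cM_i$ on the punctured disc, which equals $\cE_i$ on $(\rho/p,\infty)$.
\item[(K2)] Frobenius maps $\fN_{i-1}$ into $\fN_i$, with determinant $Z_i$ times a unit. The $p$-adic completion of $\bigoplus\fN_i$ is the \'etale $\varphi$-module of the lattice restricted to $G_{L_\infty}$.
\item[(K3)] After extending scalars to $A_{\rm inf}[1/u]$ by $u\mapsto[\pi^\flat]$, there is a semilinear action of $G_K$. It induces the given action on $e_i$ and $e_i'$.
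\end{enumerate}
Properties (K1) and (K2) are the construction in subsections~1.2 and~1.3 of \cite{Kis06}, together with (2.1.5) and (2.1.15) there. Property (K3) holds because, over $A_{\rm inf}$, the Kisin module becomes the Breuil--Kisin--Fargues module of the lattice, up to a Frobenius twist (proposition~4.34 in \cite{BMS}).

The group $G_{L_\infty}$ surjects onto the tame quotient of $G_K$. So $\overline V$ can be read off from any $G_{L_\infty}$-stable lattice, in the following standard way. Suppose that a $\varphi$-module modulo $\varpi$ contains vectors with $\varphi(x_{i-1})\in\FF^\times u^{d_i}x_i$ for $i\in\ZZ/2f$. They contribute the inertial character $\prod\tilde\omega_i^{d_i}$ to the dual representation. Give $x_i$ the \emph{weight} $\sum_{j=0}^{2f-1}p^jd_{i-j}/(q^2-1)$ and give $u$ weight $1$, so that $\varphi$ multiplies weights by $p$. Comparing base $p$ digits shows that a rank two module is generic if and only if
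\begin{equation}\label{eqGeneric}
\|\text{difference of its two weights at }i\|\ge6/(p-1)\quad\text{for all }i.
\end{equation}

\subsection{Adapted bases and norms}
We drop the index $i$ for the rest of this section. For $z,z'\in E^\times$, the \emph{local model} $\fE(z,z')$ is the $\cS$-module of sections \eqref{eqSections} with $Q\in z\cS$ and $P\in z'\cS$. It is free of rank two and generates $\cE$.

Let $\fN$ be either $\fN_i$ or a local model. For $\sigma\in J_i$, let
\[
\fN^\sigma=\fN\cap\bigl(E[[u]]e+E[[u]]u^{-\sigma}e'\bigr).
\]
This is finitely generated over $\OO[[u]]$, and $\fN^\sigma/u$ is a lattice in $E^2$. So $\fN^\sigma$ has a basis $(y,y')$ with
\[
y\equiv\beta e+*\,u^{-\sigma}e',\qquad y'\equiv\beta'u^{-\sigma}e'\pmod u,\qquad\beta,\beta'\in E^\times.
\]
We call such a basis \emph{$\sigma$-adapted}. For $\nu=\sigma+\theta$ with $0\le\theta\le1$, define $\by$ and the matrix $Y$ by
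\[
\by=(u^\theta y,y')=(\beta u^\theta e,\beta'u^{-\sigma}e')\,Y.
\]
On $(\rho,\infty)$ the matrix $Y$ is analytic and $v_t(\det Y)=0$. Its diagonal entries have constant term $1$, and all exponents in $Y-1$ are at least $\|\theta\|$.

We write norms additively. Let $\mu_t(Fy+F'y')=\min(v_t(F)-\theta t,v_t(F'))$, so that $\by$ is orthonormal. This norm does not depend on the adapted basis. Up to an additive constant it is continuous in $\nu\in\mathbb R$, because $(uy,y')$ is a basis of $u\fN^{\sigma+1}$. Replacing $v_t$ by the $u$-adic order and $t$ by $1$ defines a norm $\overline\mu$ on $\fN/\varpi$.

Let $Y_1,Y_2$ be the rows of $Y$. The \emph{defect} and the \emph{position} of $\mu_t$ are
\begin{align*}
\df(t)&=\mu_t(e\wedge e')-\mu_t(e)-\mu_t(e')=v_t(\det Y)-v_t(Y_1)-v_t(Y_2),\\
\pos(t)&=\mu_t(e')-\mu_t(e)=v(\beta/\beta')+\nu t+v_t(Y_1)-v_t(Y_2).
\end{align*}
The \emph{distance} between two norms $\mu,\mu^*$ is $\sup(\mu-\mu^*)-\inf(\mu-\mu^*)$. Compare each norm with the one that makes $e,e'$ orthogonal and takes the same values on them. This gives
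\begin{equation}\label{eqDist}
|\pos-\pos^*|\le\text{distance}\le|\pos-\pos^*|+\df+\df^*.
\end{equation}

\begin{lemma}\label{lemDefect}
We have $\df(t)\le1+t$ for $\frac12\le t\le\rho$. For $t\ge1$ we have $\df(t)\le1$ and $v_t(Y-1)\ge(t-1)\|\theta\|-1$. In both ranges $|v_t(Y_1)-v_t(Y_2)|\le N+2$.
\end{lemma}
\begin{proof}
We first find a semilinear operator which fixes $e$, multiplies $e'$ by $\zeta$, and does not decrease $\mu_t$. For a local model, the $\gamma$-semilinear operator with these values permutes the adapted bases, so it will do.

For $\fN_i$ we use $g$ and (K3). On a factor of $A_{\rm inf}\otimes_{\OO_K,\tau_i}\OO$, the valuation $v_t$ extends to the $g$-invariant valuation
\[
\textstyle\sum[x_j]\varpi^j\mapsto\min_j\bigl(jv(\varpi)+t\,v^\flat(x_j)\bigr),\qquad v^\flat(\pi^\flat)=1.
\]
The functions $\mu_t(gy)-\mu_t(y)$ and $\mu_t(gy')-\mu_t(y')$ are concave on $(0,\infty)$, with non-negative limits at $0$. They are bounded below as $t\to\infty$: there $Y^{\pm1}$ is bounded, and $g$ preserves every norm for which $e,e'$ are orthogonal. So they are non-decreasing, hence non-negative.

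Moreover $g(\pi^\flat)\equiv\overline\gamma(\pi^\flat)$ modulo $(\pi^\flat)^{p^n}$, so $g(u)/\gamma(u)\in1+(p,u^{p-1})$. For $t\ge\frac12$ it follows that $v_t(g(R)-\gamma(R))>v_t(R)+2$ for every $R$ as in lemma~\ref{lemGap}. So that lemma also holds for $g$.

Write $g$ for the operator in either case, and suppose that $\df(t)>0$. Among $y,y'$, take the vector whose column attains $v_t(Y_2)$, and divide it by its $e'$-coordinate. We get $x=Re+e'$ with $\mu_t(x)=\mu_t(e')+\df(t)$, and hence $\mu_t(Re)=\mu_t(e')$. From $gx-\zeta x=(g(R)-\zeta R)e$ we obtain
\[
\df(t)\le v_t(g(R)/R-\zeta).
\]
Lemma~\ref{lemGap} and continuity give the bounds on $\df$.

For $t\ge1$ the numbers $v_t(Y_l)$ are non-positive with sum $-\df(t)$. So $v_1(Y)\ge-1$, and the bound on $Y-1$ follows. For $t\le\rho$ we have $v_t(\det Y)=N(\rho-t)$. We also have $v_t(Y_l)\le N(\rho-t)$, because $ZY/Z(0)$ is analytic on $(\rho/p,\infty)$ and its diagonal entries have constant term $1$. The last claim follows.
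\end{proof}

\subsection{Bases of the local models}
Let $\fE=\fE(z,z')$ and $\alpha=v(z/z')$. Let $\sigma,\kappa\in J_i$ with $\kappa$ and $\kappa+1$ good, and put $c=\sigma+N-\kappa$. The vectors $\hat e=ze$ and $\hat e'=z'u^{-\sigma}e'$ form a basis of $\fE/\varpi$.

For $b\in\{c-1,c\}$ with $0\le b<2N$, let $P_b,Q_b,A_b$ be given by proposition~\ref{propTable} for the pair $(\sigma+N-b,\fl{b/2})$. Define a section of $\cE$ by
\[
X_b=\begin{cases}(Q_be+P_bu^{-\sigma}e')/Z&\text{if $b$ is odd,}\\(uQ_be+P_bu^{-\sigma}e')/Z&\text{if $b$ is even.}\end{cases}
\]
Put $x=zX_{c-1}/A_{c-1}$ and $x'=z'X_c$. In the extreme cases put $x=\hat e$ if $c=0$, and $x'=\hat e'$ if $c=2N$.

\begin{lemma}\label{lemModel}
\begin{enumerate}
\item Suppose that $0\le c\le2N$ and that $(\alpha,\lambda)$ lies in the closure of $S_N(\kappa,c)$. Then $(x,x')$ for even $c$, or $(x',x)$ for odd $c$, is a $\sigma$-adapted basis of $\fE$. It satisfies
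\begin{equation}\label{eqBeta}
v(\beta)=v(z)-\lambda,\qquad v(\beta')=v(z')+\lambda-v(p^h).
\end{equation}
Modulo $\varpi$,
\[
x=u^{-\fl{c/2}}\hat e+o\,u^{\ce{c/2}-1-N}\hat e',\qquad x'=o'u^{-\ce{c/2}}\hat e+u^{\fl{c/2}-N}\hat e',
\]
where $o,o'\in\FF$ are non-zero exactly when $\alpha$ is the left or the right end of its interval, respectively.
\item Suppose that for some $0<\theta<1$ the vectors $\hat e,\hat e'$ are orthogonal for $\overline\mu$, and that $\overline\mu(\hat e')-\overline\mu(\hat e)=\kappa-\sigma+\vartheta$ with $0<\vartheta<1$. Then $0\le c\le2N$, and $(\alpha,\lambda)\in S_N(\kappa,c)$ for some $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By proposition~\ref{propTable}, the hypothesis says that $v(A_{c-1})\le\alpha\le v(A_c)$. So $x,x'$ lie in $\fE$ and have the stated reductions. The wedge of any two elements of $\fE$ lies in $Z^{-1}\cS\,\hat e\wedge\hat e'$. The coefficient of $\hat e\wedge\hat e'$ in $Z^2x\wedge x'$ is a monic polynomial of degree $N$ divisible by $Z$. Hence $x\wedge x'=Z^{-1}\hat e\wedge\hat e'$, and we have a basis.

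The vector of even index has $e$-coordinate divisible by $u$. So the basis is adapted, and $\beta\beta'=\pm zz'/Z(0)$. Finally, $\beta'Z(0)$ is $z'P_c(0)$ for even $c$ (with $P_{2N}=Z$), and $zP_{c-1}(0)/A_{c-1}$ for odd $c$. This gives \eqref{eqBeta}.

(2) An adapted basis has $y\wedge y'\in Z^{-1}\OO[[u]]^\times\,\hat e\wedge\hat e'$, since it is a basis both of $\cE$ and of $\fE/\varpi$. So $\overline\mu(\hat e)+\overline\mu(\hat e')=N-\theta$, and
\[
2\overline\mu(\hat e)=c-\theta-\vartheta,\qquad2\overline\mu(\hat e')=2N-c+\vartheta-\theta.
\]
Every element of $\fE^\sigma$ has $\overline\mu\ge-\theta$. If its $e$-coordinate is divisible by $u$, then it has $\overline\mu\ge0$. Applied to $\hat e$ and $\hat e'$, these bounds give $0\le c\le2N$.

Suppose that $c<2N$ and $\alpha\ge v(A_c)$. Then $zX_c/A_c$ lies in $\fE^\sigma$, and its $\hat e$-coordinate reduces to $u^{-\ce{c/2}}$. So it has $\overline\mu\le-(\theta+\vartheta)/2<0$ if $c$ is even, and $\overline\mu\le-(1+\theta+\vartheta)/2<-\theta$ if $c$ is odd. Both are impossible.

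Suppose that $c>0$ and $\alpha\le v(A_{c-1})$. Then $z'X_{c-1}$ lies in $\fE^\sigma$, and its $\hat e'$-coordinate reduces to $u^{\ce{c/2}-1-N}$. So it has $\overline\mu\le-1+(\vartheta-\theta)/2<-\theta$ if $c$ is even, and $\overline\mu\le(\vartheta-\theta-1)/2<0$ if $c$ is odd. Again both are impossible.
\end{proof}

\section{Proof of theorem~\ref{main}}

The theorem and its corollaries follow from two propositions, which we prove in sections~\ref{secA} and~\ref{secB}.

\begin{proposition}\label{propA}
Suppose that \eqref{eqMain} holds for a cell and for rational points $(\alpha_i,\lambda_i)$ in the closures of the $S_i$. Then $V^*$ has a $G_{L_\infty}$-stable lattice whose $\varphi$-module modulo $\varpi$ has bases $(y_i,y_i')$ with
\begin{align*}
x_i&=u^{-\fl{c_i/2}}\bigl(*\,\varphi(y_{i-1})+o_iu^{-r_i-1}\varphi(y_{i-1}')\bigr),\\
x_i'&=u^{-\ce{c_i/2}}\bigl(o_i'\,\varphi(y_{i-1})+*\,u^{-r_i}\varphi(y_{i-1}')\bigr).
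\end{align*}
Here $(x_i,x_i')$ is $(y_i,y_i')$ for even $c_i$ and $(y_i',y_i)$ for odd $c_i$, and each $*$ lies in $\FF^\times$. The constants $o_i,o_i'\in\FF$ are non-zero exactly when $\alpha_i$ is the left or the right end of its interval, respectively.
\end{proposition}

\begin{proposition}\label{propB}
If $\overline V$ is generic, then \eqref{eqMain} holds for some cell and some points $(\alpha_i,\lambda_i)\in S_i$.
\end{proposition}

Given a cell, define numbers $\theta_i$ by
\begin{equation}\label{eqTheta}
p\theta_{i-1}=r_i+\vartheta_i,\qquad\vartheta_i=\begin{cases}\theta_i&\text{if $c_i$ is even,}\\1-\theta_i&\text{if $c_i$ is odd.}\end{cases}
\end{equation}
Each map $\theta_i\mapsto\theta_{i-1}$ contracts the interval $[\frac6{p-1},1-\frac6{p-1}]$ into itself, so all $\theta_i$ lie in it.

\begin{proof}[Proof that propositions~\ref{propA} and~\ref{propB} imply theorem~\ref{main}]
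Suppose that \eqref{eqMain} has a solution in the open segments. Then it has a rational one, and proposition~\ref{propA} applies with $o_i=o_i'=0$. For a sequence of signs $s$, select $y_i$ if $s_i=1$ and $y_i'$ if $s_i=-1$. Frobenius maps each selected vector to a constant times $u^{d_i(s)}$ times the next. This gives the inertial characters.

The two weights at $i$ differ by $\pm\theta_i$, so $\overline V$ is generic by \eqref{eqGeneric}. The map $\varphi^f$ preserves the two lines if $\sum c_i$ is even, and exchanges them otherwise. The unramified parameters are computed at the end of section~\ref{secA}. The converse is proposition~\ref{propB}.
\end{proof}

\begin{proof}[Proof of corollary~\ref{corSigns}]
Here $s$ has period $f$, and \eqref{eqMain} gives
\[
\sum_is_iv(a_i)=\sum_{c_i\text{ even}}s_i\lambda_i+\sum_{c_i\text{ odd}}s_i(\lambda_i-\alpha_i).
\]
For $N=hp^n$, the sum of all $\ell(j)$ is $v(p^{nh+(n+1)(h-1)}(h-1)!^2)$, which is even. So each term on the right is an integer, up to adding $\pm(p-1)\sigma_{i-1}$. Now $(q-1)\sigma_{i-1}\in\ZZ$, and $(p-1)\sigma_{i-1}\in\ZZ$ if $\overline\varepsilon^{\,p-1}=1$.
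\end{proof}

\begin{proof}[Proof of corollary~\ref{corInt}]
Let $\psi=\psi_1/\psi_2$. The space $H^1(G_K,\psi)$ has dimension $f$. It injects into $H^1(G_L,\psi)$, and then into $H^1(G_{L_\infty},\psi)$ by lemma~5.4.2 in \cite{GLS}, because $\psi|_{G_L}$ is neither trivial nor cyclotomic.

The last group is the cokernel of $\varphi-1$ on the $\varphi$-module of $\psi$. Each component of that module has one monomial of weight in $(-1,0)$, and by genericity this weight is less than $-1/p$. These $f$ monomials have independent classes: if $x$ has a term of negative weight, then $(\varphi-1)x$ has a term of weight less than $-1$. Let $U_i\subset H^1(G_K,\psi)$ be the preimage of the span of all of them but the $i$th. It is a proper subspace.

Take a solution of \eqref{eqMain}. The slope is $\sum\lambda_i$. It is an integer if all $c_i$ are even, so suppose that some $c_i$ is odd. Moving each point along $S_i$ by $\alpha_i\mapsto\alpha_i+s_{i-1}X$ preserves \eqref{eqMain}, and $X$ ranges over a bounded open interval. Apply proposition~\ref{propA} at its upper end. Then $o_i=0$ if $s_{i-1}=1$, and $o_i'=0$ if $s_{i-1}=-1$. So the vectors selected by $s$ span a submodule.

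By \eqref{eqTheta}, the off-diagonal terms have relative weight $\vartheta_i-1$ or $-\vartheta_i$. So the extension class is a combination of the $f$ monomials for $\psi$ or for $\psi^{-1}$. The $i$th monomial occurs exactly when $\alpha_i$ is an end of its interval. In particular the extension is not split. The lower end of the range of $X$ gives a non-split extension in the opposite order.

Since $\psi_1\ne\psi_2$ on $G_{L_\infty}$, the stable lattices form a path in the tree of $V^*$, and only its ends have non-split reduction. So the dual of the given lattice is one of the two just found. Its class lies in no $U_i$, so every $(\alpha_i,\lambda_i)$ is an end of $S_i$. At an end, $\lambda_i$ is an integer.
\end{proof}

\section{Proof of proposition~\ref{propA}}\label{secA}

Choose $z_i,z_i'\in E$ of valuations $\alpha_i/2$ and $-\alpha_i/2$. Let $(y_i,y_i')$ be the $\sigma_i$-adapted basis of $\fE(z_i,z_i')$ given by part~(1) of lemma~\ref{lemModel}. Form $\by_i$ and $Y_i$ with the $\theta_i$ of \eqref{eqTheta}, and put
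\begin{equation}\label{eqZ}
\bz_i=\bigl(\beta_{i-1}a_{i-1}u^{p\theta_{i-1}}e_i,\ \beta_{i-1}'p^{h_{i-1}}a_{i-1}^{-1}u^{-p\sigma_{i-1}}e_i'\bigr).
\end{equation}
Then $\varphi(\by_{i-1})=\bz_i\,\varphi(Y_{i-1})$. By \eqref{eqMain} and \eqref{eqBeta}, the two constants in $\bz_i$ are $z_i$ and $z_i'$ times units.

Write $\by_i=\bz_i\Phi_i$, and let $\hat P_b,\hat Q_b,\hat Z$ denote the polynomials divided by their leading terms. Up to those units, a scalar power of $u$, and a swap of the columns,
\[
\Phi_i=\frac1{\hat Z}\begin{pmatrix}\hat Q_{c_i-1}&(z_i'A_{c_i}/z_i)\,u^{-\vartheta_i}\hat Q_{c_i}\\(z_i/z_i'A_{c_i-1})\,u^{\vartheta_i-1}\hat P_{c_i-1}&\hat P_{c_i}\end{pmatrix}.
\]
(If $c_i=0$ or $c_i=2N_i$, the first or second column is a standard basis vector.) This matrix has determinant $1/\hat Z$, so it is invertible on $[0,\rho)$. By proposition~\ref{propTable} its entries have $v_t\ge-1-t$ for $1/p<t<\rho$. So conjugation by $\Phi_i$ lowers $v_t$ by less than $4$.

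By lemma~\ref{lemDefect} we have $v_\rho(\varphi(Y_i)-1)\ge6\frac{p-2}{p-1}-1\ge\frac92$. Fix $\frac56<t<\rho$ with $v_t(\varphi(Y_i)-1)\ge\frac{17}4$ for all $i$. On $\cA_{\theta_i}^+$, the map $\varphi$ raises $v_t$ by at least $(p-1)\|\theta_i\|t>5$.

Consider tuples $X_i\in1+\cA_{\theta_i}^+$ with $v_t(X_i-1)\ge\frac14$. By lemma~\ref{lemFact} we can factor
\[
\Phi_i^{-1}\varphi(Y_{i-1}X_{i-1})\Phi_i=\Xi_i^+\Xi_i^-.
\]
The estimates above show that $(X_i)\mapsto(\Xi_i^+)$ is a contraction of this set of tuples into itself. Let $(X_i)$ be its fixed point. Then $\mathbf b_i=\by_iX_i$ is a basis of $\cE_i=\cM_i$ on $[t,\infty)$, and on the circle $\{t\}$ it satisfies
\[
\mathbf b_i=\varphi(\mathbf b_{i-1})\,\Phi_i(\Xi_i^-)^{-1}.
\]
The matrix on the right is invertible on $(0,t]$, where $\varphi^*\cM_{i-1}=\cM_i$. So this equation extends $\mathbf b_i$ to a basis on $[t/p,\infty)$, then on $[t/p^2,\infty)$, and so on.

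Remove the formal factors $u^{\theta_i}$. We have found a basis of $\bigoplus\cM_i$ over the Robba ring in which Frobenius and its inverse have integral matrices. Base change from the bounded Robba ring to the Robba ring is fully faithful on \'etale $\varphi$-modules (theorem~6.3.3 in \cite{Ked}). So by (K2) this basis spans the $\varphi$-module of a $G_{L_\infty}$-stable lattice in $V^*$. Since $\Xi_i^-\equiv1\bmod\varpi$, the reduction is given by $\overline\Phi_i$. The stated formulas follow from part~(1) of lemma~\ref{lemModel} and the equation $p\sigma_{i-1}-\sigma_i=N_i-c_i-r_i$.\qed

\medskip
The same computation gives the constants $C_s$. For each $i$, take the vector $x/z_i$ or $x'/z_i'$ of lemma~\ref{lemModel} that is selected by $s$. Let $k_i$ be its coefficient of $e_i$ at $u=0$ if $s_i=1$, and its coefficient of $u^{-\sigma_i}e_i'$ if $s_i=-1$. These numbers do not depend on $a$. Going once around the cycle, the $z_i$ and $z_i'$ cancel. So the constant by which $\varphi^f$ acts is the reduction of
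\[
\prod_{s_i=1}k_ia_i\prod_{s_i=-1}k_ip^{h_i}a_i^{-1},
\]
and this is the value of arithmetic Frobenius on the corresponding character of $\overline V$.

\section{Proof of proposition~\ref{propB}}\label{secB}

After enlarging $E$, choose the lattice in $V^*$ with semisimple reduction, so that $\bigoplus\fN_i/\varpi$ has bases in which $\varphi$ is monomial. The weights of subsection~\ref{subKisin} define norms $\overline\mu_i^{\,0}$ with $\varphi^*\overline\mu_{i-1}^{\,0}=\overline\mu_i^{\,0}$. Norms on $\fN_i/\varpi$, up to constants, form a tree with edges of length $1$. By \eqref{eqGeneric}, each $\overline\mu_i^{\,0}$ is at distance at least $6/(p-1)$ from every vertex.

For $\nu=(\nu_i)\in\mathbb R^f$, write $\nu_i=\sigma_i+\theta_i$ with $\sigma_i\in J_i$ and $0\le\theta_i<1$. Form $\by_i$, $Y_i$, $\mu_{i,t}$ and $\overline\mu_i$ from $\fN_i$. Define $\Phi_i$ by $\by_i=\varphi(\by_{i-1})\Phi_i$, and put
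\[
\delta_i(t)=-v_t(\Phi_i)-v_t(\Phi_i^{-1}).
\]
This is the distance between $\mu_{i,t}$ and $\varphi^*\mu_{i-1,pt}$. By (K2) it is convex on $[0,\rho]$ and vanishes at $0$, so it is non-decreasing. Its derivative $\delta_i'(0)$ is the distance between $\overline\mu_i$ and $\varphi^*\overline\mu_{i-1}$. We prove three claims.

\medskip
\emph{Claim 1.} There is a $\nu$ such that $\mu_{i,\rho}$ and $\varphi^*\mu_{i-1,p\rho}$ have the same position for all $i$.

\emph{Claim 2.} For this $\nu$, the norms $\overline\mu_i$ and $\overline\mu_i^{\,0}$ lie in the same open edge, and
\[
v_\rho(\varphi(Y_{i-1})-1)>2>\delta_i(\rho).
\]

\emph{Claim 3.} Let $\bz_i$ be given by \eqref{eqZ}, and let $z_i,z_i'$ be its two constants. Then $\fE(z_i,z_i')$ has a $\sigma_i$-adapted basis with leading coefficients $\beta_i,\beta_i'$ whose matrix with respect to $\bz_i$ is congruent to $\Phi_i$ modulo $\varpi$.

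\begin{proof}[Proof of claim 1]
Let $\Delta_i(t)$ be the position of $\varphi^*\mu_{i-1,pt}$ minus the position of $\mu_{i,t}$. It is continuous in $\nu$. For $\frac12\le t\le\rho$, equation \eqref{eqDist} and lemma~\ref{lemDefect} give
\[
|\Delta_i(t)|\le\delta_i(t)\le|\Delta_i(t)|+3.
\]
Hence $|\Delta_i(\frac12)|\le|\Delta_i(\rho)|+3$. The same lemma gives
\[
\Delta_i(\rho)-\Delta_i(\tfrac12)=(\rho-\tfrac12)(p\nu_{i-1}-\nu_i)+O(1),
\]
with an error bounded independently of $\nu$.

Consider the cube $[-M,M]^f$ for large $M$. On the face $\nu_{i-1}=M$ this difference exceeds $3$, which forces $\Delta_i(\rho)>0$. In the same way $\Delta_i(\rho)<0$ on the opposite face. By the Poincar\'e--Miranda theorem, the functions $\Delta_i(\rho)$ have a common zero.
\end{proof}

\begin{proof}[Proof of claim 2]
Let $d_i$ be the distance from $\overline\mu_i$ to $\overline\mu_i^{\,0}$. Pullback by $\varphi$ multiplies distances by $p$, so $pd_{i-1}\le d_i+\delta_i'(0)$. By convexity,
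\[
(p-1)\max_id_i\le\max_i\delta_i(\rho)/\rho.
\]
By claim~1 and \eqref{eqDist} we have $\delta_i(\rho)\le\df_i(\rho)+\df_{i-1}(p-1)\le2+\rho$. So $(p-1)d_i<4$. Hence the two norms lie in the same open edge, and $(p-1)\|\theta_i\|>2$.

Lemma~\ref{lemDefect} now gives $v_{p-1}(Y_i-1)>0$, so $\df_i(p-1)=0$. Repeating the estimate, we get $\delta_i(\rho)\le1+\rho<2$ and $(p-1)\|\theta_i\|\ge5-1/\rho\ge\frac{47}{12}$. Therefore $(p-2)\|\theta_i\|>3$, and one more application of lemma~\ref{lemDefect} completes the proof.
\end{proof}

\begin{proof}[Proof of claim 3]
Take $t<\rho$ so close to $\rho$ that the inequalities of claim~2 hold at $t$. By lemma~\ref{lemFact},
\[
\Phi_i^{-1}\varphi(Y_{i-1})\Phi_i=\Xi^-\Xi^+.
\]
Since $\by_i=\bz_i\varphi(Y_{i-1})\Phi_i$, on the circle $\{t\}$ we have
\[
\by_i(\Xi^+)^{-1}=\bz_i\Phi_i\Xi^-.
\]
The left side is a basis of $\cE_i$ on $[t,\infty)$, by (K1). The right side is a basis of $\cE_i$ on $(0,t]$. After removing the formal powers of $u$, they glue to a basis on the punctured disc.

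By the left side, this basis is meromorphic at $0$ and has the adapted shape there, with leading coefficients $\beta_i,\beta_i'$. By the right side, its matrix with respect to $\bz_i$ is integral, has integral inverse, and is congruent to $\Phi_i$. A function on the punctured disc which is meromorphic at $0$ and has integral coefficients lies in $\cS$. So this is a basis of $\fE(z_i,z_i')$.
\end{proof}

By claim~2 we can change each $\theta_i$ within $(0,1)$ so that $\overline\mu_i=\overline\mu_i^{\,0}$ up to a constant. This changes none of the adapted bases, and afterwards $\overline\mu_i=\varphi^*\overline\mu_{i-1}$ up to a constant. By claim~3, the norm $\overline\mu$ of $\fE(z_i,z_i')$ then makes $\bz_i$ orthonormal up to a constant. So $\hat e,\hat e'$ are orthogonal, and
\[
\overline\mu(\hat e')-\overline\mu(\hat e)=p\sigma_{i-1}+p\theta_{i-1}-\sigma_i.
\]
The number $p\theta_{i-1}$ lies in $(6,p-6)$. It is not an integer, because $\overline\mu_i^{\,0}$ is not a vertex. Put
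\[
r_i=\fl{p\theta_{i-1}},\qquad\kappa_i=p\sigma_{i-1}+r_i,\qquad c_i=\sigma_i+N_i-\kappa_i,\qquad\alpha_i=v(z_i/z_i').
\]
Part~(2) of lemma~\ref{lemModel} shows that $(c_i,r_i)_i$ is a cell and that $(\alpha_i,\lambda_i)\in S_i$ for some $\lambda_i$. The valuations of $\beta_i$ and $\beta_i'$ do not depend on the adapted basis, so \eqref{eqBeta} applies to them. With \eqref{eqZ} it gives
\[
\alpha_{i+1}=v(\beta_i/\beta_i')+2v(a_i)-v(p^{h_i})=\alpha_i-2\lambda_i+2v(a_i),
\]
which is \eqref{eqMain}.\qed

\end{document}
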